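\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\smt}{\mathrm{smt}}
\newcommand{\ball}{\mathrm{ball}}

\begin{document}

\title{Steiner Trees for Low Dimensional Terminals, in One Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for any fixed $\eps>0$, the length of the minimum Steiner tree of a planar point set can be $(1+\eps)$-approximated in one pass over a dynamic stream, in polylogarithmic space and time. This answers a question of Czumaj, Jiang, Krauthgamer and Vesel\'y. Only the terminals have to be low dimensional. The space bound extends to doubling subsets of high dimensional space and, offline, Steiner tree and Steiner forest have approximation schemes whenever doubling terminals lie in an arbitrary metric space.
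\end{abstract}

\section{Introduction}

The Steiner tree problem asks for a shortest network connecting a given set $P$ of \emph{terminals} in a metric space $\mathcal X$. The network may branch at any point of $\mathcal X$, and such extra branching points are called \emph{Steiner points}. This is a basic problem of network design, with uses ranging from circuit layout to phylogeny.

\paragraph{Approximating Steiner trees.}
The problem is APX-hard in general metrics \cite{BP89}, and in high dimensions under both the $\ell_1$ norm \cite{Tre00} and the Euclidean norm \cite{Bar26}. Approximation schemes are known in the Euclidean plane and in fixed dimension \cite{Aro98,Mit99,RS98}, and in planar graphs \cite{BKM09}. Chan, Hu and Jiang \cite{CHJ18} and Bartal and Gottlieb \cite{BG21} gave schemes for metrics of bounded doubling dimension, which also handle Steiner forest. There, the dimension bound applies to the Steiner points as well as to the terminals. All these schemes are dynamic programs that hold the entire input in memory.

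\paragraph{Geometric streams.}
In the model of Indyk \cite{Ind04}, the terminals are points of the grid $[\Delta]^d=\{1,\dots,\Delta\}^d$ that are inserted and deleted one at a time. The algorithm reads the updates once, and its memory should be polylogarithmic in $\Delta$. It has no room for a tree, so its task is to estimate the length of one. Frahling, Indyk and Sohler \cite{FIS08} obtained a $(1+\eps)$-estimate for the minimum \emph{spanning} tree in fixed dimension. This estimates the Steiner tree up to the Steiner ratio, which in the plane is at least $2/\sqrt3\approx1.1547$.

Czumaj, Jiang, Krauthgamer and Vesel\'y \cite{CJKV24} matched this ratio for planar Steiner forest with $k$ colors, in $\mathrm{poly}(k\log\Delta)$ space and time. They singled out the improvement to $1+\eps$, even for $k=1$, as a major open question. We know of no earlier algorithm in this model that beats the Steiner ratio.

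\paragraph{One low dimensional side.}
Har-Peled and Kumar \cite{HK13} studied nearest neighbor search where the queries lie in a doubling subspace $\mathcal M$ and the data is arbitrary. They describe a point $x$ by its closest point $\alpha(x)\in\mathcal M$ and its \emph{height} $h(x)$, the distance from $x$ to $\mathcal M$. The height fixes the scale at which $x$ sees $\mathcal M$: up to a factor of $1+\eps$, all that matters is a net of spacing about $\eps h(x)$, within distance about $h(x)/\eps$ of $\alpha(x)$. Recently, Driemel et al.\ \cite{DHPSY26} gave approximation schemes for $k$-median and facility location when only the clients, or only the centers, are doubling. Neither work considers Steiner trees or streams.

\paragraph{The problem.}
Here we ask whether a stream of low dimensional terminals admits a $(1+\eps)$-estimate of its Steiner tree. The length of a spanning tree is a sum, over all scales, of quantities that can be sampled locally. No such formula is apparent for Steiner trees. The Steiner points are not part of the input, and a single subtree of Steiner points may serve terminals at many scales at once.

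\paragraph{Our results.}
Let $P\subseteq[\Delta]^d$ have doubling dimension $\tau$, and allow Steiner points anywhere in $\RR^d$. We estimate the length of the minimum Steiner tree within a factor of $1\pm\eps$, in one pass over a dynamic stream, using
\[
 \bigl(2^{1/\eps}\,d\log\Delta\bigr)^{O(\tau)}
\]
bits (Theorem~\ref{thm:stream}). In the plane this is $2^{O(1/\eps)}\log^{O(1)}\Delta$, and for fixed $\eps$ the running time is polylogarithmic as well. This settles the question of \cite{CJKV24}. The same ratio follows for Steiner forest, although with post-processing time exponential in $k$.

The proof applies the idea of Har-Peled and Kumar with the terminals in the role of $\mathcal M$, and the points of the unknown optimal tree in the role of the data. We slice the tree by height into bands, each spanning $O(1/\eps)$ dyadic scales. The slicing is cheap because the height changes no faster than the length. Within a band only a net of the terminals matters, and the projection $\alpha$ splits the band into small independent instances, which we sample. The averaging over scales is a geometric relative of the argument of Borchers and Du \cite{BD97}. The shifted grids follow Arora \cite{Aro98}, and the sampling follows \cite{CRT05,FIS08}.

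Heights are also useful offline. We show that if doubling terminals lie in an \emph{arbitrary} finite metric space, then one can discard all but a doubling set of Steiner points. This gives approximation schemes for Steiner tree and Steiner forest with no assumption on the ambient space (Theorem~\ref{thm:metric}).

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the model, recalls the case of spanning trees, and introduces heights. Section~\ref{sec:formula} approximates the Steiner tree by a sum of local terms, and Section~\ref{sec:stream} estimates this sum in a stream. Section~\ref{sec:metric} treats arbitrary metric spaces, and Section~\ref{sec:concl} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem and Model}

\paragraph{The Problem.}
The norm $\|\cdot\|$ on $\RR^d$ is either $\ell_2$ or $\ell_1$, so that $\|x\|\le\|x\|_1\le d\|x\|$. Balls are closed. A \emph{network} $F$ is a finite union of segments, and $|F|$ is its length. For a nonempty $P\subseteq[\Delta]^d$, with $\Delta\geq 2$, let $\opt$ be the minimum length of a connected network containing $P$. We want to estimate $\opt$. The minimum spanning tree satisfies $\mst(P)\le2\,\opt$.

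\paragraph{Model.}
The algorithm knows $d$, $\Delta$, $\eps$, and a bound $\tau\ge1$ on the \emph{doubling dimension} of the final set $P$. That is, every ball in $P$ can be covered by $2^\tau$ balls of half the radius. One can always take $\tau=O(d)$. Iterating the definition gives the following packing bound: for $a\ge b>0$, a subset of $P$ with diameter at most $a$ and pairwise distances greater than $2b$ has at most $(2a/b)^\tau$ points.

We use the standard sparse recovery sketch.

\begin{lemma}[see \cite{Gan07,CF14}]\label{lem:sparse}
For vectors with $U$ coordinates and entries in $\{0,\dots,M\}$, and for any $S$ and $\gamma$, there is a randomized linear sketch with the following property. With probability at least $1-\gamma$, it returns the vector if it has at most $S$ nonzero entries, and reports that it is dense otherwise. Its size, update time and query time are polynomial in $S$ and $\log(UM/\gamma)$.
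\end{lemma}

\paragraph{Clusters.}
For a finite set $A$ and $s>0$, join every two points of $A$ at distance at most $s$. The connected components of this graph are the \emph{$s$-clusters} of $A$, and $c_s(A)$ is their number. They correspond to the connected components of $\bigcup_{a\in A}\ball(a,s/2)$.

\begin{observation}\label{obs:join}
If $A$ is covered by $\kappa$ connected sets, then adding at most $\kappa-1$ segments, each of length at most $s$ and joining two points of $A$, connects every $s$-cluster of $A$.
\end{observation}

\begin{lemma}\label{lem:prune}
Let $W$ be a finite union of balls, with $c$ connected components, and let $F$ be a network. There is a forest with at most $2(c-1)$ edges, whose nodes are the components of $W$ and some additional points, such that:
(A)~every edge is realized by a segment whose ends lie in its two nodes;
(B)~these segments have total length at most $|F|$; and
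(C)~any two components of $W$ that are connected in $F\cup W$ are connected in the forest.
\end{lemma}

\begin{proof}
Subdivide the segments of $F$ where they meet each other, and where they enter or leave $W$. Contract each component of $W$ to a marked node. In the resulting finite graph, take a minimal forest that connects the same pairs of marked nodes. Replace every maximal path through unmarked nodes of degree two by one segment. Now all unmarked nodes have degree at least three, so a tree with $c'\ge2$ marked nodes has at most $2c'-3$ edges.
\end{proof}

\subsection{Warm-up exercise: Spanning Trees}

Kruskal's algorithm shows that
\[
 \mst(P)=\int_0^\infty \bigl(c_s(P)-1\bigr)\,ds .
\]
This is the formula behind \cite{CRT05,FIS08}. At scale $s$, the terminals can be rounded to a grid somewhat finer than $s$. A cluster of small diameter is then visible inside a window with few grid cells. Clusters of large diameter are few, since each of them contains a long stretch of the tree. Hence $c_s(P)$ can be estimated from a few random windows.

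In this formula every edge of the tree is assigned to scales by its length. For Steiner trees we assign every \emph{point} of the tree to a scale, namely its distance from the terminals.

\subsection{Heights}

For a point $x$, let $\alpha(x)$ be a terminal closest to $x$, and let $h(x)=\|x-\alpha(x)\|$ be the \emph{height} of $x$. The function $h$ is $1$-Lipschitz. Fix an optimal Steiner tree $T$, viewed as an abstract tree with straight edges in which every non-terminal vertex has degree at least three.

\begin{lemma}\label{lem:height}
For every $r=2^i$, $i\in\ZZ$, one can choose a level $z_r\in[r/2,r]$ that is not the height of any vertex of $T$, so that the numbers $N_r=|\{x\in T: h(x)=z_r\}|$ satisfy
\[
 \text{\rm(A)}\ \ \sum_r rN_r\le 2\,\opt,
 \qquad\qquad
 \text{\rm(B)}\ \ c_{2r}(P)-1\le N_r .
\]
\end{lemma}

\begin{proof}
(A) Let $N(z)$ be the number of points of $T$ of height $z$. By Banach's indicatrix theorem, applied to each edge, $\int_0^\infty N(z)\,dz$ is the total variation of $h$ along $T$. This is at most $\opt$. The set of $z\in[r/2,r]$ at which $N(z)$ is at most its mean over this interval has positive measure. Pick $z_r$ in this set, avoiding the heights of the vertices. Then $rN_r\le2\int_{r/2}^rN(z)\,dz$, and we sum over $r$.

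(B) Cutting $T$ at the points of height $z_r$ leaves $N_r+1$ subtrees. On each of them either $h\le z_r$ throughout, or $h\ge z_r$ throughout. A subtree that contains terminals is of the first kind. It then lies in one component of $\bigcup_{p\in P}\ball(p,r)$, so its terminals lie in one $2r$-cluster.
\end{proof}

\section{A Local Formula for the Steiner Tree}\label{sec:formula}

In this section we approximate $\opt$ by a sum of terms, each determined by the rounded terminals in one box. The doubling dimension plays no role yet.

\subsection{The construction}

\paragraph{Bands.}
Fix an integer $t\ge2$, which will be $\Theta(1/\eps)$, and let $L=\lceil(\log_2(d\Delta)+2)/t\rceil+1$. Pick $u\in\{0,\dots,t-1\}$ uniformly at random, and set
\[
 r_j=2^{(j-1)t+u-2},\qquad j=0,\dots,L.
\]
Thus $r_0\le1/8$, $r_1\ge1/4$ and $r_L\ge d\Delta$. Every power of two appears in this list with probability at most $1/t$, so Lemma~\ref{lem:height}(A) gives
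\begin{equation}\label{eq:shift}
 \Ex\Bigl[\,\sum_{j=0}^L r_jN_{r_j}\Bigr]\le \frac{2\,\opt}{t}.
\end{equation}
For $0\le j<L$, \emph{band} $j$ is the range of scales from $r=r_j$ to $R=r_{j+1}=2^tr$. When one band is under discussion we omit the index $j$ from its parameters.

\paragraph{Pixels and boxes.}
Let $s=\max(1,\lfloor r/d\rfloor)$, so that $s\ge r/(2d)$. Let $D$ be the smallest multiple of $s$ with
\begin{equation}\label{eq:D}
 D\ge tLd^3R^2/r .
\end{equation}
Since $R^2/r\ge\max(1,r)\ge s$, we have $D\le2tLd^3R^2/r$. Pick $\xi\in\{0,\dots,D-1\}^d$ uniformly at random. The half-open cubes of the grid $\xi+s\ZZ^d$ are the \emph{pixels}, and those of the grid $\xi+D\ZZ^d$ are the \emph{boxes}. Every box is a union of pixels.

The \emph{representative} of a terminal is the lowest corner of its pixel. It is within distance $d(s-1)\le r$ of the terminal. Let $A$ be the set of representatives, and let $n_j=|A|$. For a box $Q$, put $A_Q=A\cap Q$. Let $m_j$ be the number of nonempty boxes.

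\paragraph{The value of a box.}
For $K\subseteq A$, let $U(K)=\bigcup_{a\in K}\ball(a,2r)$, and let $\st(K)$ be the minimum length of a network $F$ such that $F\cup U(K)$ is connected. The minimum exists by Lemma~\ref{lem:prune} and compactness. For a nonempty box $Q$, define
\[
 g(Q)=\sum_{K}\st(K)\;+\;6R\,\bigl(c_{4R}(A_Q)-1\bigr),
\]
where $K$ ranges over the $4R$-clusters of $A_Q$. Informally, travel close to the terminals is free, as the lower bands pay for it, and connections much longer than $R$ are left to the higher bands. Finally, let
\[
 Z_j=\sum_{Q\text{ nonempty}}g(Q)
 \qquad\text{and}\qquad
 Z=\sum_{j=0}^{L-1}Z_j .
\]

\subsection{Analysis}

\begin{lemma}\label{lem:count}
For every fixed $u$, we have $\Ex[n_j-1]\le4d^2\opt/r$ and $\Ex[m_j-1]\le2d\,\opt/D$.
\end{lemma}

\begin{proof}
Terminals $p$ and $q$ lie in different pixels with probability at most $\|p-q\|_1/s$. The number of nonempty pixels exceeds the number of minimum spanning tree edges separated in this way by at most one. So $\Ex[n_j-1]\le d\,\mst(P)/s\le4d^2\opt/r$. The argument for boxes is identical.
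\end{proof}

\subsubsection{The sum is not too small}

\begin{lemma}\label{lem:lower}
For every outcome of the random choices,
\[
 \opt\le Z+\sum_{j=0}^{L-1}\bigl(12\,r_jN_{r_j}+6\,r_{j+1}(m_j-1)\bigr).
\]
\end{lemma}

\begin{proof}
We build networks $H_0,\dots,H_L$ such that every $6r_j$-cluster of $P$ is connected in $H_j\cup P$. As $6r_0<1$, we can take $H_0$ to be empty. As $r_L\ge d\Delta$, the network $H_L$ connects all of $P$.

Suppose that $H_j$ is given, and consider band $j$. Let $F$ be the union of optimal networks for $\st(K)$, over all nonempty boxes $Q$ and all $4R$-clusters $K$ of $A_Q$. Let $\kappa$ be the number of these clusters. Then
\[
 |F|+6R(\kappa-m_j)\le Z_j .
\]
Let $W=\{x:h(x)\le3r\}$. Its components correspond to the $6r$-clusters of $P$, so by Lemma~\ref{lem:height}(B) there are at most $N_r+1$ of them. For each $K$, the set $U(K)$ lies in $W$ and contains all the terminals represented in $K$. Hence $P$ meets at most $\kappa$ components of $F\cup W$.

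Apply Lemma~\ref{lem:prune} to $W$ and $F$. The resulting segments have at most $4N_r$ ends. Join each end $x\in W$ to $\alpha(x)$. This costs at most $3r$, and $\alpha(x)$ lies in the same component of $W$ as $x$. Add all these segments to $H_j$. The terminals in each component of $W$ were already connected, so $P$ is now covered by at most $\kappa$ connected sets. By Observation~\ref{obs:join}, a further length of $6R(\kappa-1)$ connects every $6R$-cluster of $P$. This defines $H_{j+1}$, and
\[
 |H_{j+1}|-|H_j|\le|F|+12rN_r+6R(\kappa-1)\le Z_j+12rN_r+6R(m_j-1).
\]
Summing over $j$ proves the claim.
\end{proof}

\subsubsection{The sum is not too large}

Fix $u$ and a band $j$. Cut $T$ at all its points of height $z_r$ or $z_R$, and note that $z_r<z_R$. A resulting subtree is a \emph{ground piece} if its heights are at most $z_r$, and a \emph{band piece} if they lie in $[z_r,z_R]$. Let $\lambda_j$ be the total length of the band pieces. Band pieces of different bands do not overlap, so
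\begin{equation}\label{eq:lambda}
 \sum_j\lambda_j\le\opt .
\end{equation}
Subdivide the edges of the band pieces into segments of length at most $R$, using at most $\lambda_j/R$ new vertices.

Define a graph $\Gamma$ whose vertices are the points of $A$ and the vertices of the band pieces. Give each vertex $x$ a \emph{label} $a(x)\in A$. A point of $A$ is its own label, and a vertex $x$ of a band piece is labeled by the representative of its projection $\alpha(x)$. The graph has three kinds of edges:
\begin{itemize}
 \item \emph{paid edges}, which are the edges of the band pieces;
 \item \emph{ties}, which join each vertex $x$ of a band piece with $h(x)=z_r$ to $a(x)$;
 \item \emph{short edges}, which join points of $A$ at distance at most $4r$.
\end{itemize}
The graph $\Gamma$ depends on $\xi$ only through $\xi\bmod s$.

\begin{lemma}\label{lem:gamma}
(A)~The labels of adjacent vertices of $\Gamma$ are within distance $4R$ of each other.
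(B)~$\Gamma$ has at most $n_j+13\,\opt/r$ vertices.
(C)~$\Gamma$ has at most $N_R+1$ connected components.
\end{lemma}

\begin{proof}
(A) A vertex $x$ of a band piece satisfies $\|x-a(x)\|\le R+r$. So the labels at the ends of a paid edge are within distance $2(R+r)+R\le4R$. The ends of a tie have the same label, and short edges have length at most $4r$.

(B) A band piece contains no terminal. Before the subdivision, its leaves are therefore cut points, and its other vertices have degree at least three. Each cut point is a leaf of two subtrees, so the band pieces have at most $4(N_r+N_R)$ vertices in total. By Lemma~\ref{lem:height}(A), $N_r\le2\,\opt/r$ and $N_R\le2\,\opt/R\le\opt/r$. The subdivision adds at most $\opt/r$ vertices.

(C) Assign each band piece to the component of $\Gamma$ that contains it. A ground piece is connected and lies in $U(A)$, so it lies in one component of $U(A)$. The centers of the balls of that component are connected by short edges, and we assign the piece to their component of $\Gamma$.

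Two pieces that share a cut point $x$ of height $z_r$ receive the same assignment. This is clear if they are of the same kind. Otherwise it follows from the tie at $x$, because $x\in\ball(a(x),2r)$. Thus the assignment is constant on each of the $N_R+1$ subtrees obtained by cutting $T$ at height $z_R$ alone.

It remains to see that every component of $\Gamma$ is assigned some piece. A component containing a vertex of a band piece is assigned that piece. A point $a\in A$ represents a terminal $p\in\ball(a,2r)$, and the ground piece containing $p$ is assigned to the component of $a$.
\end{proof}

Fix a spanning forest of $\Gamma$, as a function of $\xi\bmod s$. Let $Y_j$ be the number of its edges whose two labels lie in different boxes.

\begin{lemma}\label{lem:upper}
We have $Z_j\le\lambda_j+6R(N_R+Y_j)$, and $\Ex[R\,Y_j]\le68\,\opt/(tL)$.
\end{lemma}

\begin{proof}
Delete these $Y_j$ edges from the forest. By Lemma~\ref{lem:gamma}(C), at most $N_R+1+Y_j$ trees remain. By Lemma~\ref{lem:gamma}(A), all the labels in one such tree belong to a single $4R$-cluster $K$ of a single set $A_Q$. Discard the trees that contain no point of $A$. For each $K$, let $\kappa_K$ be the number of remaining trees with labels in $K$, and let $F_K$ be the union of their paid edges.

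In each of these trees, the paid edges together with the balls $\ball(a,2r)$ around its points $a\in A$ form a connected set. Indeed, a tie joins a center to a point of its ball, and the two balls at the ends of a short edge intersect. Every point of $K$ lies in one of the trees. So $F_K\cup U(K)$ has at most $\kappa_K$ components, and Observation~\ref{obs:join} gives $\st(K)\le|F_K|+4R(\kappa_K-1)$. Therefore
\[
 g(Q)\le\sum_K|F_K|+6R\Bigl(\sum_K\kappa_K-1\Bigr).
\]
Distinct clusters use distinct paid edges, and at least one box is nonempty. Summing over $Q$ gives the first claim.

Now condition on $\xi\bmod s$. This fixes the pixels, the labels and the forest, while the boxes are still shifted uniformly by multiples of $s$. Two labels at distance at most $4R$ are then separated with probability at most $4dR/D$. The forest has at most $n_j-1+13\,\opt/r$ edges, and by Lemma~\ref{lem:count} this has expectation at most $17d^2\opt/r$. Hence $\Ex[R\,Y_j]\le68d^3R^2\opt/(rD)$, and \eqref{eq:D} completes the proof.
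\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:formula}
For every $d$, every nonempty $P\subseteq[\Delta]^d$ and every $t\ge2$, we have $\Ex\,|Z-\opt|=O(\opt/t)$. The hidden constant is absolute.
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:lower} and~\ref{lem:upper}, together with \eqref{eq:lambda}, give
\[
 |Z-\opt|\le18\sum_{j=0}^Lr_jN_{r_j}+6\sum_{j=0}^{L-1}r_{j+1}\bigl(Y_j+m_j-1\bigr).
\]
The first sum is bounded in expectation by \eqref{eq:shift}. Each of the $L$ terms of the second sum has expectation $O(\opt/(tL))$, by Lemma~\ref{lem:upper}, Lemma~\ref{lem:count} and \eqref{eq:D}.
\end{proof}

\section{Estimating the Steiner Tree in a Stream}\label{sec:stream}

It remains to estimate each $Z_j$ by sampling boxes. For the band at hand, put
\[
 G=6R\,(2dD/r)^\tau,\qquad
 \eta=\frac{r}{tLd^2},\qquad
 S=\bigl\lceil L\,(G/\eta)^2\bigr\rceil .
\]
The ratios $D/r$, $R/r$ and $r/\eta$ are all at most $(2^td\log\Delta)^{O(1)}$. Hence $20L\le S\le(2^td\log\Delta)^{O(\tau)}$.

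\subsection{Evaluating a box}

The next lemma is the only place where the streaming algorithm needs the terminals to be doubling.

\begin{lemma}\label{lem:G}
Every nonempty box satisfies $g(Q)\le6R\,(c_{4r}(A_Q)-1)\le G$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:join}, $\st(K)\le4R(c_{4r}(K)-1)$ for every $4R$-cluster $K$ of $A_Q$. This gives the first inequality. Terminals at distance at most $2r$ have representatives at distance at most $4r$, so $c_{4r}(A_Q)\le c_{2r}(P\cap Q)$. Choose one terminal from each $2r$-cluster of $P\cap Q$. These terminals have pairwise distances greater than $2r$ and diameter at most $dD$. By the packing bound there are at most $(2dD/r)^\tau$ of them.
\end{proof}

\begin{lemma}\label{lem:eval}
Given $A_Q$, one can deterministically compute a number $\tilde g(Q)\in[0,2G]$ with
\[
 |\tilde g(Q)-g(Q)|\le g(Q)/t+2\eta\,\bigl(c_{4r}(A_Q)-1\bigr),
\]
in space polynomial in $|A_Q|$, $d$, $t$ and $\log\Delta$. For $d=2$ and fixed $t$, such a number can be computed in time polynomial in $|A_Q|$ and $\log\Delta$.
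\end{lemma}

\begin{proof}
Consider a $4R$-cluster $K$ of $A_Q$, and let $c=c_{4r}(K)$. If $c=1$ then $\st(K)=0$, so assume that $c\ge2$. Let $V$ consist of $K$ and a grid of spacing $\delta=\eta/(8d)$ in the bounding box of $K$. Define the \emph{weight} of a segment as the length of its part outside $U(K)$. Every connected network that contains $K$ has weight at least $\st(K)$.

Conversely, apply Lemma~\ref{lem:prune} to $U(K)$ and an optimal network for $\st(K)$. We get at most $2(c-1)$ segments. We may assume that their ends lie in the bounding box, since clamping coordinates to the box increases no distance and fixes $K$. Move each end to a grid point at distance at most $d\delta$. If the end was in $\ball(a,2r)$ for some $a\in K$, also join the grid point to $a$, at weight at most $d\delta$. Finally, add all segments of length at most $4r$ between points of $K$, which have weight zero.

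The result is a connected graph that spans $K$ and at most $4(c-1)$ further points of $V$. Its weight is at most $\st(K)+8d\delta(c-1)=\st(K)+\eta(c-1)$. It thus suffices to enumerate the sets of at most $4(c-1)$ grid points, and for each to compute a minimum spanning tree of its union with $K$. This takes polynomial space. The weights involve only square roots, and we compute them precisely enough to add an error of at most $\eta(c-1)$.

For $d=2$ and fixed $t$, the set $V$ has size polynomial in $|K|$ and $\log\Delta$. Draw all segments between points of $V$, make their crossings into vertices, and weigh the edges as above. In this planar graph, the optimal Steiner tree for $K$ has weight between $\st(K)$ and $\st(K)+\eta(c-1)$. Borradaile, Klein and Mathieu \cite{BKM09} compute, for fixed $t$, a $(1+1/t)$-approximate Steiner tree in an edge-weighted planar graph with $N$ vertices in $O(N\log N)$ time. We run their algorithm.

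Summing over $K$ gives the error bound, and Lemma~\ref{lem:G} then gives $\tilde g(Q)\le2G$.
\end{proof}

\subsection{The sketch}

\paragraph{Preprocessing.}
Choose $u$, and choose the shift $\xi$ of each band. For each band and each $\ell=0,\dots,\lceil d\log_2\Delta\rceil$, choose a pairwise independent hash function that \emph{selects} every box with probability $2^{-\ell}$.

\paragraph{Processing an update.}
For each band and each $\ell$, consider the vector that counts the terminals in every pixel of every selected box. An insertion or a deletion changes at most one of its entries. We maintain this vector in the sketch of Lemma~\ref{lem:sparse}, with sparsity $S$. The failure probabilities are set so that, with probability at least $19/20$, all the sketches are correct.

\paragraph{Answering a query.}
For band $j$, take the smallest $\ell$ for which the sketch returns its vector. The vector reveals $A_Q$ for every selected box $Q$, so we can compute
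\[
 X_{j,\ell}=2^\ell\sum_{Q\text{ selected and nonempty}}\tilde g(Q).
\]
Return the sum of these values over the $L$ bands. If some band has no such $\ell$, return zero.

\paragraph{Correctness.}
Let $\tilde Z_j=\sum_Q\tilde g(Q)$, where the sum is over all nonempty boxes.

\begin{lemma}\label{lem:sample}
Fix $u$ and the shifts. For each band $j$ there is an index $\ell^*$ such that
(A)~the vector of index $\ell^*$ has at most $S$ nonzero entries with probability at least $1-1/(20L)$, and
(B)~$\Ex\bigl[\sum_{\ell\le\ell^*}|X_{j,\ell}-\tilde Z_j|\bigr]\le90\,\eta\,(n_j-1)$.
\end{lemma}

\begin{proof}
If $n_j\le S$, take $\ell^*=0$. Then all boxes are selected and $X_{j,0}=\tilde Z_j$.

Otherwise, let $\ell^*$ be the smallest integer with $2^{-\ell^*}n_j\le S/(20L)$. It is in range since $n_j\le\Delta^d$, and $2^{\ell^*}<40Ln_j/S$. The expected number of nonzero entries is $2^{-\ell^*}n_j$, so (A) is Markov's inequality.

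Each $X_{j,\ell}$ has mean $\tilde Z_j$. By pairwise independence its variance is at most $2^\ell m_j(2G)^2$, and $m_j\le n_j$. The expectation in (B) is therefore at most
\[
 \sum_{\ell\le\ell^*}2G\sqrt{2^\ell n_j}
 \le7G\sqrt{2^{\ell^*}n_j}
 \le45\,n_j\,G\sqrt{L/S}
 \le45\,\eta\,n_j
 \le90\,\eta\,(n_j-1).\qedhere
\]
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:stream}
Let $P\subseteq[\Delta]^d$ be given by a stream of insertions and deletions, and let it have doubling dimension at most $\tau$ in the $\ell_2$ or $\ell_1$ norm. For every $\eps\in(0,1)$, there is a one-pass algorithm that, with probability at least $3/4$, estimates the length of the minimum Steiner tree of $P$ in $\RR^d$ within a factor of $1\pm\eps$. It uses $(2^{1/\eps}d\log\Delta)^{O(\tau)}$ bits of space, and the same bound holds for the time per update.

For $d=2$ and fixed $\eps$, the space, the update time and the time to produce the estimate are all $\log^{O(1)}\Delta$.
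\end{theorem}

\begin{proof}
With probability at least $9/10$, all the sketches are correct and the event of Lemma~\ref{lem:sample}(A) holds in every band. In this case each band uses an index $\ell\le\ell^*$, and the output differs from $\opt$ by at most
\[
 |Z-\opt|+\sum_j|\tilde Z_j-Z_j|+\sum_j\sum_{\ell\le\ell^*}|X_{j,\ell}-\tilde Z_j| .
\]
Write $\eta_j$ for the value of $\eta$ in band $j$. By Lemma~\ref{lem:eval}, $|\tilde Z_j-Z_j|\le Z_j/t+2\eta_j(n_j-1)$. By Lemma~\ref{lem:count}, $\Ex[\eta_j(n_j-1)]\le4\,\opt/(tL)$. With Theorem~\ref{thm:formula} and Lemma~\ref{lem:sample}(B), it follows that the displayed quantity has expectation at most $C\,\opt/t$, for an absolute constant $C\geq 1$. Set $t=\lceil10C/\eps\rceil$. By Markov's inequality, the quantity exceeds $\eps\,\opt$ with probability at most $1/10$.

There are $O(Ld\log\Delta)$ sketches, each of size polynomial in $S$ and $d\log\Delta$. A recovered box has at most $S$ representatives. The remaining bounds now follow from Lemmas~\ref{lem:sparse} and~\ref{lem:eval}.
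\end{proof}

In the Steiner \emph{forest} problem of \cite{CJKV24}, each terminal arrives with one of $k$ colors, and every color class has to be connected. The following reduction is the exponential-time approach they describe for spanning tree sketches.

\begin{corollary}
The length of the minimum Steiner forest can be estimated within a factor of $1\pm\eps$, with probability at least $3/4$, in one pass and with $k^2(2^{1/\eps}d\log(k\Delta))^{O(\tau)}$ bits.
\end{corollary}

\begin{proof}
Keep one copy of the sketches for each color, all with the same random choices. By linearity, adding copies gives the sketches of any union of color classes. Such a union has doubling dimension at most $2\tau$. Take the median of $O(k)$ independent repetitions. Then, with probability at least $3/4$, the estimates for all $2^k$ unions are correct. The optimal forest has length equal to the minimum, over all partitions of the colors into groups, of the sum of the Steiner tree lengths of the groups. We enumerate the partitions.
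\end{proof}

\section{Steiner Trees in Arbitrary Metric Spaces}\label{sec:metric}

We now leave the streaming model. Let $\mathcal X$ be any metric space with $n$ points, and let $P\subseteq\mathcal X$ have doubling dimension $\tau$. Define $\alpha$ and $h$ as before. For $B\subseteq\mathcal Y\subseteq\mathcal X$, let $\smt_{\mathcal Y}(B)$ be the length of a minimum Steiner tree of $B$ that uses only points of $\mathcal Y$. Fix an integer $t\ge2$, and let $q=2^t$.

\begin{lemma}[\cite{BD97}]\label{lem:BD}
For every $P'\subseteq P$, there are subsets $B_1,\dots,B_m$ of $P'$, each of size at most $q$, that form a connected hypergraph on $P'$ and satisfy $\sum_i\smt_{\mathcal X}(B_i)\le(1+1/t)\,\smt_{\mathcal X}(P')$.
\end{lemma}

\paragraph{Construction.}
Consider each power of two $r$ such that some pair of terminals has distance in $(r/2,r]$. Let $\delta=r/(tq)$, and let $P_r$ be a maximal subset of $P$ with pairwise distances greater than $\delta$. For every $B\subseteq P_r$ with at most $q$ points and diameter at most $2r$, compute a minimum Steiner tree $T_B$ in $\mathcal X$. This takes $3^qn^{O(1)}$ time \cite{DW71}, and we may assume that $T_B$ has fewer than $q$ vertices outside $B$. \emph{Keep} the vertices of $T_B$ whose height exceeds $\delta$. Let $\mathcal Y$ consist of $P$ and all the kept points.

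Solving small instances on net points is familiar from banyans \cite{RS98,BG21}. Here the filtering by height is what makes $\mathcal Y$ doubling.

\begin{lemma}\label{lem:Ycost}
For every $P'\subseteq P$, we have $\smt_{\mathcal Y}(P')\le(1+1/t)(1+12/t)\,\smt_{\mathcal X}(P')$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:BD}, it suffices to show that $\smt_{\mathcal Y}(B')\le(1+12/t)\smt_{\mathcal X}(B')$ whenever $2\le|B'|\le q$. Let the diameter of $B'$ lie in $(r/2,r]$, so that $\smt_{\mathcal X}(B')>r/2$. Move each point of $B'$ to a point of $P_r$ within distance $\delta$, and let $B$ be the resulting set. It has diameter at most $2r$, and $T_B$ has length at most $\smt_{\mathcal X}(B')+q\delta$.

Replace each vertex $x$ of $T_B$ of height at most $\delta$ by $\alpha(x)$. Each of the fewer than $2q$ edges grows by at most $2\delta$. Joining $B'$ to $B$ costs at most another $q\delta$. The resulting network uses only points of $\mathcal Y$, and its length exceeds $\smt_{\mathcal X}(B')$ by at most $6q\delta=6r/t\le12\,\smt_{\mathcal X}(B')/t$.
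\end{proof}

\begin{lemma}\label{lem:Ydim}
The space $\mathcal Y$ has doubling dimension $O(qt\tau)$.
\end{lemma}

\begin{proof}
The tree $T_B$ has length at most $2qr$. So a point $x$ kept at scale $r$ is within distance $2qr$ of every point of its set $B$, and
\begin{equation}\label{eq:kept}
 r/(tq)<h(x)\le2qr .
\end{equation}
Consider a ball of radius $\rho$ in $\mathcal Y$. Its points of height at most $\rho/4$ have projections in a subset of $P$ of diameter less than $4\rho$. Cover this subset by $2^{4\tau}$ balls of radius $\rho/4$. Doubling their radii covers the points themselves.

Let $w>\rho/4$ be the smallest height among the remaining points of the ball. These points have heights in $[w,9w]$, and are within distance $8w$ of each other. By \eqref{eq:kept}, they were kept at scales $r$ with $w/(2q)\le r<9tqw$, and there are $O(t)$ such scales. For one such scale, all the sets $B$ that contributed these points lie in a region of diameter at most $8w+4qr\le20qr$. By the packing bound, this region contains $2^{O(t\tau)}$ points of $P_r$. So there are $2^{O(qt\tau)}$ such sets $B$, and each contributes fewer than $q$ points. We cover every remaining point by a ball of its own.
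\end{proof}

\begin{theorem}\label{thm:metric}
Let $\mathcal X$ be a metric space with $n$ points, let $P\subseteq\mathcal X$ have doubling dimension $\tau$, and let $\eps\in(0,1)$. Put $\tau'=\tau\,2^{O(1/\eps)}$. In time $2^{O(\tau')}n^{O(1)}$ one can compute a subspace $\mathcal Y\supseteq P$ of doubling dimension at most $\tau'$, in which every subset of $P$ has a Steiner tree within a factor of $1+\eps$ of its optimum in $\mathcal X$.

Consequently, for every fixed $\tau$, Steiner tree and Steiner forest have randomized polynomial time approximation schemes on such instances.
\end{theorem}

\begin{proof}
Take $t=\lceil 19/\eps\rceil$, and use Lemmas~\ref{lem:Ycost} and~\ref{lem:Ydim}. There are at most $|P|^2$ scales and, by the packing bound, at most $|P|\,2^{O(qt\tau)}$ sets $B$ at each scale. This gives the running time.

Applying Lemma~\ref{lem:Ycost} to the terminals of each tree of an optimal forest shows that the restriction to $\mathcal Y$ loses a factor of at most $1+\eps$. Chan, Hu and Jiang \cite{CHJ18} give a randomized polynomial time approximation scheme for Steiner forest in metrics of any fixed doubling dimension. We run it on $\mathcal Y$.
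\end{proof}

\section{Conclusions}\label{sec:concl}

Slicing an optimal Steiner tree by its distance from the terminals turns its length into a sum of local terms. As a result, in low dimensions and for fixed accuracy, a stream reveals the length of the Steiner tree in polylogarithmic space, just as it does for the spanning tree.

Several questions remain. Our space bound is exponential in $1/\eps$, because a band spans $\Theta(1/\eps)$ scales, and we do not know whether a polynomial dependence is possible. For $d\ge3$ we evaluate boxes by brute force, so the space is small but the post-processing is slow. For Steiner forest, it would be interesting to combine the ratio $1+\eps$ with the $\mathrm{poly}(k\log\Delta)$ running time of \cite{CJKV24}. Finally, the argument does not apply as it stands to the traveling salesman problem, where parity constraints pass from one band to the next.

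\end{document}
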